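\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{foll}{Corollary}[section]
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\centerline{\Large\bf The boundary of the Lagrange spectrum has measure zero}
\vspace*{8mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Lagrange spectrum $\LL$ consists of the finite values of
$$\mu(\alpha)=\limsup_{q\to\infty}\bigl(q\|q\alpha\|\bigr)^{-1}.$$
The endpoints of its gaps accumulate on a set of positive Hausdorff dimension, even next to Hall's ray. We prove that this set has Lebesgue measure zero, so that almost every point of $\LL$ is an interior point. Above the critical level of Moreira's dimension function, the boundary of $\LL$ has locally box dimension less than $1$. The same holds for the Markoff spectrum. In particular, the counterexamples to Malyshev's statement on attainable numbers form a set whose closure has measure zero.
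\end{abstract}

\section{Introduction}

Our subject is the boundary $\partial\LL$ of the Lagrange spectrum, that is, the closure of the set of endpoints of its gaps.

For a doubly infinite sequence $A=(a_i)$ of positive integers put
$$\lambda_i(A)=[a_i;a_{i+1},\ldots]+[0;a_{i-1},a_{i-2},\ldots],\qquad M(A)=\sup_i\lambda_i(A).$$
The finite values of $M(A)$ form the Markoff spectrum $\MM$, and those of $\limsup\lambda_i(A)$ form $\LL$. Both sets are closed, $\LL\subset\MM$, and every $t\in\MM$ can be written as $\lambda_0(A)=M(A)$, see \cite{CF}. The spectra are discrete below $3$ and contain the ray $[c_F,\infty)$, where $c_F=4.5278\ldots$ \cite{Fr}.

An irrational $\alpha$ is \textit{attainable} if $|\alpha-p/q|\le1/(\mu(\alpha)q^2)$ for infinitely many $p/q$. Malyshev \cite{Mal} asserted that each point of $\LL$ is the Lagrange constant of an attainable number. Gayfulin \cite{Gay} disproved this and showed that every exception is the left endpoint of a gap. This leads to the question of how large a part of the spectrum is approached by gaps.

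Let $\Sigma_t=\{A:M(A)\le t\}$. By the dimension of a set of sequences we mean the Hausdorff dimension of the set of their right halves $[0;a_1,a_2,\ldots]$. Put $D(t)=\dim\Sigma_t$. Moreira \cite{Mor} proved that $D$ is continuous and that the parts of $\LL$ and $\MM$ below $t$ have dimension $\min(1,2D(t))$. The least $t$ with $D(t)=1/2$ is $t_1=3.334384\ldots$ \cite{MMPV}, and $D(\sqrt{12})>1/2$. Matheus and Moreira \cite{MM} proved that $\LL$ and $\MM$ have the same interior. Hence
\begin{equation}\label{incl}
\partial\LL\subset\partial\MM,\qquad \MM\setminus\LL\subset\partial\MM.
\end{equation}

Between $t_1$ and $c_F$ there are both gaps and intervals. Erazo, Matheus and Moreira \cite{EMM} showed that $\partial\LL$ has positive dimension near $4.08$, near $4.5213$, and immediately before the last gap. With the help of a computer, Yamada \cite{Yam} found two intervals of $\LL$ between $4.511$ and $c_F$. The theorem of Algom, Rodriguez Hertz and Wang \cite{ARW} on convolutions gives positive measure to the sums of Cantor sets which occur when $D(t)>1/2$. These results leave open whether the gaps accumulate on a set of positive measure. We show that they do not.

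\section{Main results}

\begin{theor}\label{T1}
The sets $\partial\LL$ and $\partial\MM$ have Lebesgue measure zero.
\end{theor}

Thus almost every real number lies inside a gap or inside an interval of the spectrum. Above the critical level there is a power saving.

\begin{theor}\label{T2}
If $D(T)>1/2$, then $\partial\LL\cap[T,\infty)$ and $\partial\MM\cap[T,\infty)$ have upper box dimension less than $1$.
\end{theor}

The next statement follows at once from these theorems, (\ref{incl}) and Gayfulin's result.

\begin{foll}
The following sets have closures of measure zero: $\MM\setminus\LL$, the set of isolated points of $\LL$, and the set of $\lambda\in\LL$ which are not Lagrange constants of attainable numbers. If $D(T)>1/2$, then for some $\theta<1$ the spectrum $\LL$ has $O(\varepsilon^{-\theta})$ gaps of length at least $\varepsilon$ in $[T,\infty)$.
\end{foll}

We shall find intervals of $\MM$ near a typical boundary point at a positive proportion of all scales. They come from an auxiliary theorem. Let $\mathcal S$ be a finite set of words of the same even length with letters in $\{1,2,3,4\}$, and let $\mathcal S^*$ be the set of their finite concatenations. Put
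$$K=\{[0;w_1,w_2,\ldots]:w_i\in\mathcal S\},\qquad
K^*=\{-1/[0;\overleftarrow{w_1},\overleftarrow{w_2},\ldots]:w_i\in\mathcal S\},$$
where the arrow reverses a word.

\begin{theor}\label{T3}
If $\dim K>1/2$, there is an open set $U\subset PSL_2(\mathbb R)$ such that $K\cap gK\ne\emptyset$ for all $g\in U$, and $K^*\cap g_0K^*\ne\emptyset$ for some $g_0\in U$.
\end{theor}

Several ideas below are borrowed. The insertion of a harmless continuation between two admissible ones comes from \cite{Mor,MM}, and the counting of holes is the mean porosity argument \cite{KR}. The renormalization of pairs of Cantor sets is that of Moreira and Yoccoz \cite{MY}, who obtained stable intersections for generic pairs. Our pair cannot be perturbed. We use instead the three-step scheme of effective equidistribution \cite{BFLM,LM}, with the multislicing argument of B\'enard and He \cite{BH} as its middle step. Lemma \ref{mix} is close in spirit to \cite{ARW}.

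The proof gives no explicit interval. It does not settle Berstein's conjecture $[4.1,4.52]\subset\LL$, nor Moreira's question on the monotonicity of the local dimension.

Sections 3 and 4 deduce Theorems \ref{T1} and \ref{T2} from Theorem \ref{T3}, whose proof occupies Sections 5--8.

\section{A set of sequences without exits is thin}

For a word $w=(w_1,\ldots,w_n)$ put
$$F_w(y)=[0;w_1,\ldots,w_{n-1},w_n+y],\qquad x_w=F_w(0),\qquad r_w=[0;w_n,\ldots,w_1].$$
Let $q(w)$ be the denominator of $x_w$, let $s_w=q(w)^{-2}$, and let $\phi_r(y)=y/(1+ry)$. Then
\begin{equation}\label{cf}
F_w(y)=x_w+(-1)^ns_w\phi_{r_w}(y),\qquad q(uv)=q(u)q(v)(1+r_ux_v).
\end{equation}
Inside a word, $2_n$ denotes the letter $2$ repeated $n$ times, and similarly $1_n$.

Let $\mathcal T$ be a set of one-sided infinite sequences of one of two types. For \textit{type} $p=2$ all letters are at most $3$. For \textit{type} $p=3$ all letters are at most $4$, and the pairs $(1,4)$ and $(2,4)$ do not occur. A \textit{node} is a word with which some element of $\mathcal T$ begins. A word
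$$e=(k+1,p)\quad\text{or}\quad e=(k,1,p)$$
is an \textit{exit} at the node $w$ if there are two elements of $\mathcal T$ beginning with $w$ such that all infinite continued fractions beginning with $we$ lie between them.

Put $\gamma_2=10/17$ and $\gamma_3=0.42$.

\begin{lem}\label{thin}
Let all elements of $\mathcal T$ begin with a nonempty word $v$, and let $R\ge q(v)$. Suppose that there is no exit at any node $w$ which begins with $v$ and has $q(w)<R$. Cut each element of $\mathcal T$ at its first node with $q\ge R$. The number of nodes so obtained is $\ll(R/q(v))^{\gamma_p}$, with an absolute constant.
\end{lem}

\begin{proof}
Suppose that a node $w$ without an exit can be followed by two different letters, and let $k$ be the least letter which can follow it. Then all complete quotients which follow $w$ lie between $k+p/(p+1)$ and $k+1+1/p$. So $w$ is followed by $(k+1)$ or by $(k,1)$, and then by a letter at least $p$. We call these two words branching steps. At any other node the step is the only possible letter. Write $\gamma=\gamma_p$.

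Let $p=3$. The steps $(k,1)$ and $(2)$ must be followed by $3$, and we include this letter in them. For $k=1,2,3$ the two branching steps multiply $q$ by at least $(7,7)$, $(3,11)$ and $(4,15)$ respectively. Since $2\cdot7^{-\gamma}<1$ and $3^{-\gamma}+11^{-\gamma}<1$, the sum of the weights $q^{-\gamma}$ does not increase when a node is replaced by its successors.

Let $p=2$. Give a node the weight $q^{-\gamma}$ if it was reached by a branching step, and $2^\gamma q^{-\gamma}$ otherwise. Both branching steps multiply $q$ by $k+1+r_w$. At a node of the second kind the total weight does not increase, because $2\cdot2^{-\gamma}\le2^\gamma$. At a node of the first kind the next letter is at least $2$. A single step then multiplies $q$ by at least $2$, and a branching step by at least $13/4$. As $(13/4)^{10}>2^{17}$, the total weight again does not increase.

In both cases we stop as soon as $q\ge R$. Every final node has $q\ll R$, which proves the lemma.
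\end{proof}

The continued fractions with letters at most $3$ and at most $4$ have dimensions $0.70566\ldots$ and $0.78894\ldots$ \cite{Jen}. So the numbers of such words with $q\le R$ are $\ll R^{\gamma'_2}$ and $\ll R^{\gamma'_3}$, where $\gamma_2'=1.4114$ and $\gamma'_3=1.578$. For both types
\begin{equation}\label{expo}
\gamma_p+\gamma_p'<2-\kappa,\qquad \kappa=1/4000.
\end{equation}

We shall always follow an exit by at least two letters $2$. At the letters of the exit other than the first one we then have
\begin{equation}\label{safe}
\lambda_i<2+\tfrac34+\tfrac37<3.2\quad(p=2),\qquad \lambda_i<3+\tfrac45+\tfrac37<4.3\quad(p=3).
\end{equation}
Also $\lambda_i<3.2$ at any letter $1$, and at any letter $2$ which has a letter $\ge2$ on one side and a letter $\ge2$ or the pair $(1,1)$ on the other.

\begin{lem}\label{sft}
Let $3.3\le t<T\le4$ and $D(t)\ge1/2$. For some $t'<T$ the set $\Sigma_{t'}$ contains a transitive subshift of finite type $X$ with $\overline2\in X$ and $\dim X\ge D(t)$.
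\end{lem}

\begin{proof}
Fix $t''\in(t,T)$. For large $n$, the sequences whose factors of length $n$ all occur in $\Sigma_t$ form a subshift of finite type inside $\Sigma_{t''}$. One of its transitive components, $X_0$, has dimension at least $D(t)$.

Fix the letters $a_i$, $i\le1$, of an element of $X_0$. The possible right halves form a set of type $2$ and of dimension $\dim X_0>\gamma_2/2$. By Lemma \ref{thin} this set has an exit. Continue the exit by $\overline2$. Up to the first letter of the exit, each $\lambda_i$ of the new sequence lies between its values on two elements of $X_0$, by monotonicity. After that it is below $3.2$. So $\Sigma_{t''}$ contains a sequence leading from $X_0$ to $\overline2$.

Reversal preserves $q$, and therefore dimension, so there is also a sequence leading back. Let $X$ consist of the sequences all of whose factors of a fixed large length occur in $X_0$ or in one of these two.
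\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

It is enough to consider $T\le4$ with $D(T)>1/2$.

\begin{lem}\label{unif}
There is $T'<T$ such that the set
$$Y=\{[0;y_1,y_2,\ldots]:M(\overline2,y_1,y_2,\ldots)\le T'\}$$
has the following property. For each $C$ there is $c>0$ such that $F_u(Y)+F_v(Y)$ contains an interval of length $cs_u$ whenever $u,v$ are words with $1/C\le s_u/s_v\le C$.
\end{lem}

\begin{proof}
Apply Lemma \ref{sft} to some $t<T$ with $D(t)>1/2$, and fix $T'\in(\max(t,t'),T)$. Let $N$ be large. Let $\mathcal S$ consist of the factors of $X$ of a fixed even length which begin and end with $2_N$. They can be concatenated freely in $X$, and $\dim K>1/2$ if the length is large.

Take $U$ and $g_0$ from Theorem \ref{T3}. Then $g_0(-1/r')=-1/r$ for two points of $K^*$, and so
$$g_0(y)=\phi_{-r}\bigl(z+\lambda\phi_{r'}(y)\bigr)$$
with $z\in\mathbb R$ and $\lambda>0$. Choose long words $a,b\in\mathcal S^*$ with $r_a,r_b$ close to $r,r'$, and put
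$$u'=(u,2_i,a),\qquad v'=(v,1_{2j},2_N,b).$$
The parity of $i$ is chosen to make the total length of $u'$ and $v'$ odd. For large $N$ we have $F_{u'}(K)\subset F_u(Y)$ and $F_{v'}(K)\subset F_v(Y)$.

By (\ref{cf}), as $i,j\to\infty$,
$$\log(s_{v'}/s_{u'})=2i\log(1+\sqrt2)-4j\log\tfrac{1+\sqrt5}2+c(u,v)+o(1),$$
where $c(u,v)$ is bounded and the error is uniform. The two logarithms are linearly independent over $\mathbb Q$. Hence $s_{v'}/s_{u'}$ can be made close to $\lambda$ with $i,j$ bounded in terms of $C$.

The equation $F_{u'}(x)+F_{v'}(y)=\tau$ reads
$$x=\phi_{-r_{u'}}\Bigl(\pm\frac{\tau-x_{u'}-x_{v'}}{s_{u'}}+\frac{s_{v'}}{s_{u'}}\phi_{r_{v'}}(y)\Bigr).$$
For $\tau$ in an interval of length $\gg s_{u'}$ the map on the right belongs to $U$, so there is a solution with $x,y\in K$.
\end{proof}

Let $\mathcal J$ be $[T,4.4)$ or $[4.4,4.53]$, and consider the sequences with $\lambda_0(A)=M(A)\in\mathcal J$. A letter $4$ gives $\lambda_i>4.4$, and a letter $4$ next to $1$ or $2$ gives $\lambda_i>4+\frac13+\frac15>4.53$. So the halves of our sequences, read outwards, are of type $2$ in the first case and of type $3$ in the second.

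Let $Q$ be a large power of $2$. The $n$-th \textit{box} of $A$ consists of $a_0$ and the two halves of $A$, each cut at its first node with $q\ge Q^n$. Collect all our sequences with a given $n$-th box. Call the box \textit{open} if the set of their right halves and the set of their left halves both have an exit at a node with $q<Q^{n+1}$.

\begin{lem}\label{hole}
There are $c,C>0$, depending on $T$ and $Q$, with the following property. If $n$ is large and the $n$-th box of $A$ is open, then $\MM$ contains an interval of length $cQ^{-2n}$ lying within $CQ^{-2n}$ of $M(A)$.
\end{lem}

\begin{proof}
Put $t=M(A)$ and $\delta=Q^{-2n}$. Extend the box on each side to the node in question, and then by the exit and by $(2,2)$. Let $B=(b_i)$ be any sequence with letters at most $4$ which continues this word. Then $|\lambda_0(B)-t|\le2\delta$.

Let $m$ be the position of the first letter of the right exit, and let $A',A''$ be the two sequences between which this exit lies. Their Markoff values are at most $t+2\delta$. Let $1\le i\le m$. The number $[b_i;b_{i+1},\ldots]$ lies between the corresponding numbers for $A'$ and $A''$, at distance $\gg\delta q(b_1,\ldots,b_i)^2$ from both. The other summand of $\lambda_i$ differs by at most $\delta$ for the three sequences. Therefore
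$$\lambda_i(B)\le t+3\delta-c'\delta q(b_1,\ldots,b_i)^2$$
with some $c'>0$. The same holds on the left. So there is $i_0$, independent of $n$, such that between the two exits only the indices $|i|\le i_0$ can give a value exceeding $\lambda_0(B)$.

Now we separate these values. Put $y=[0;b_1,b_2,\ldots]$ and $\alpha_i=[b_i;b_{i+1},\ldots]\ge6/5$. With the left half fixed,
$$\frac{\partial\lambda_0}{\partial y}=1,\qquad\frac{\partial\lambda_i}{\partial y}=-\alpha_i^2\,\frac{\partial\lambda_{i-1}}{\partial y}.$$
Hence $|\partial(\lambda_i-\lambda_j)/\partial y|\gg1$ for distinct $i,j\in[-i_0,i_0]$. Continue the left half by $\overline2$ and the right half by $(2_h,1,1,\overline2)$, where $1\le h\le(2i_0+1)^2$. The resulting values of $y$ are $\gg\delta$ apart. For small $c''$, each pair $i,j$ satisfies $|\lambda_i-\lambda_j|<c''\delta$ for at most one $h$. Choose an $h$ for which no pair does.

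Finally, cut both final runs of $2$'s after a large bounded number of letters, and append arbitrary elements of $Y$. By (\ref{safe}) and the definition of $Y$, all values beyond the first letters of the exits are less than $\lambda_0$. So for all these sequences $M(B)=\lambda_i(B)$ with one and the same $i$, and $|M(B)-t|\le3\delta$. Their Markoff values form a set $b_i+F_u(Y)+F_v(Y)$ with $s_u\asymp s_v\asymp\delta$. It remains to use Lemma \ref{unif}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By (\ref{incl}) it suffices to treat $\partial\MM\cap\mathcal J$. There is an absolute $C_0$ such that each box has at most $C_0Q^4$ successors. By Lemma \ref{thin} and (\ref{expo}), it has at most $C_0Q^{2-\kappa}$ if it is not open. Choose $Q$ with $2C_0\le Q^{\kappa/4}$, and let $N$ be large.

Consider first the sequences with fewer than $\kappa N/16$ open boxes among the first $N$. The number of their $N$-th boxes is
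$$\ll(2C_0)^NQ^{(2-\kappa)N+\kappa N/4}\le Q^{(2-\kappa/2)N}.$$
Each box confines $M(A)$ to an interval of length $O(Q^{-2N})$.

For the remaining points of $\partial\MM$, fix $m$ large in terms of the constants of Lemma \ref{hole}. Let $n$ run through one residue class modulo $2m$, and divide the line into cells of length $Q^{-2(n-m)}$, starting either from $0$ or from $1/3$. This gives $4m$ nested systems, in which every cell has $b=Q^{4m}$ subcells.

The endpoints of the two divisions with the same $n$ are at least a third of a cell apart. So if the $n$-th box of $A$ is open and $n$ is large, then in one of these divisions the cell of $M(A)$ contains the whole interval of Lemma \ref{hole}. This cell has a subcell disjoint from $\partial\MM$. For each remaining point this happens $\gg N$ times in one system.

In that system, divide the mass of each cell equally among its subcells which meet $\partial\MM$. The cell of length $\asymp Q^{-2N}$ containing our point receives mass $\gg Q^{-2N}(1-1/b)^{-c'N}$, with $c'>0$. So the number of such cells is $\ll Q^{2N}(1-1/b)^{c'N}$. The two estimates prove the theorem.
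\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $t_2$ be the largest $t$ with $D(t)=1/2$. Below $t_1$ the set $\MM$ has measure zero by Moreira's theorem, and above $t_2$ we use Theorem \ref{T2}.

Suppose that $t_1<t_2$, and define boxes for a closed interval $\mathcal J\subset(t_1,t_2)$. If there are open boxes for arbitrarily large $n$, the beginning of the proof of Lemma \ref{hole} gives a sequence $B$, ending in $\overline2$ on both sides, with $t_1<M(B)<t_2$. By Lemma \ref{sft} there is a transitive subshift of finite type $X\ni\overline2$ with $\dim X\ge1/2$, all of whose Markoff values are less than $M(B)$. Adding the long factors of $B$, we obtain a strictly larger transitive subshift of finite type inside $\Sigma_{t_2}$. Its dimension is strictly larger, which contradicts $D(t_2)=1/2$.

So there are no open boxes for large $n$, and the first estimate in the previous proof gives $\dim(\MM\cap\mathcal J)<1$.
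\end{proof}

\section{Renormalization of a pair of Cantor sets}

From now on $\mathcal S$ is fixed, $d=\dim K$ and $\sigma=2d-1>0$. The sets $K$ and $K^*$ carry probability measures $m$ and $m^*$ which give mass $\asymp\delta^d$ to small intervals of length $\delta$ centred on these sets.

We identify $w\in\mathcal S^*$ with $F_w\in G=PSL_2(\mathbb R)$, and put $\xi_w=-1/r_w$. Integrals over $G$ are taken with respect to Haar measure. Distances and dyadic cubes refer to a fixed smooth embedding of $G$ in $\mathbb R^3$. We only use them on a bounded part of $G$.

Fix a smooth even function $\psi$ with $1_{[-1,1]}\le\psi\le1_{[-2,2]}$. For two measures on the line put
$$N_\delta(g;m_1,m_2)=\frac1\delta\iint\psi\Bigl(\frac{x-gy}\delta\Bigr)dm_1(x)\,dm_2(y).$$
This function of $g$ has Lipschitz constant $O(\delta^{-2})$. We write $N_\delta$ when both measures are $m$, and $N^*_\delta$ when both are $m^*$. The next lemma is the usual Fourier proof of Marstrand's theorem.

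\begin{lem}\label{sob}
Let $m_1,m_2$ be supported in $[-6,2]$, with $m_i(I)\ll|I|^d$ for all intervals of length at least $\delta_0\ge0$. If $0<\delta'\le\delta\le1$, then on any bounded part of $G$
$$\int|N_\delta(g;m_1,m_2)-N_{\delta'}(g;m_1,m_2)|^2dg\ll\delta^\sigma+\delta_0^{2d}/\delta'.$$
\end{lem}

\begin{proof}
We work locally in $g$ and discard the part of $m_2$ near the pole of $g$, which contributes nothing. Write $gy=z+\lambda\chi(y)$, where $\lambda\asymp1$ and $\chi$ runs through a one-parameter family. As a function of $z$, the quantity $N_\delta$ is a convolution. By Plancherel's theorem we must estimate
$$\iint|\widehat m_1(\xi)|^2\,|\widehat{\chi m_2}(\lambda\xi)|^2\,|\widehat\psi(\delta\xi)-\widehat\psi(\delta'\xi)|^2\,d\xi\,d\lambda.$$
For $R\ge1$, the mean square of each of the first two transforms over $|\xi|\ll R$ is $\ll\max(1/R,\delta_0)^d$. Integrating first in $\lambda$, we see that the range $|\xi|\asymp R$ contributes
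$$\ll R\max(1/R,\delta_0)^{2d}\min\bigl(\delta R,1,(\delta'R)^{-1}\bigr)^2.$$
The range $|\xi|\le1$ contributes $O(\delta^2)$. It remains to sum over dyadic $R$.
\end{proof}

In particular $N_\delta$ and $N_\delta^*$ converge in $L^2_{\rm loc}$, as $\delta\to0$, to functions $N$ and $N^*$.

By (\ref{cf}), for $a,b\in\mathcal S^*$,
\begin{equation}\label{ren}
a^{-1}gb=\phi_{-r_a}\circ\chi\circ\phi_{r_b},\qquad \chi(y)=\frac{g(x_b+s_by)-x_a}{s_a}.
\end{equation}
Put $z=(g(x_b)-x_a)/s_a$ and $\lambda=g'(x_b)s_b/s_a$. If $g$ is bounded, $z\ll1$ and $\lambda\asymp1$, then $\chi$ is within $O(s_b)$ of the affine map $z+\lambda y$.

Let $C_1$ bound $s_w/s_{wu}$ for $u\in\mathcal S$. Fix $\Omega=\{g:\|g\|<R_0\}$ containing all maps $\phi_{-r}(z+\lambda\phi_{r'}(y))$ with $r,r'\in[0,1]$, $|z|\le4$ and $1/(2C_1)\le\lambda\le2$. Let $C_2$ be large in terms of $\Omega$. For a small power $\rho$ of $1/2$ put
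$$W=\{w\in\mathcal S^*:\rho/C_2\le s_w\le C_2\rho\},\qquad \#W\asymp\rho^{-d}.$$
Below, implied constants never depend on $\rho$, and $o(1)$ refers to $\rho\to0$.

A \textit{step} with label $(a,b)\in W^2$ leads from $g\in\Omega$ to $a^{-1}gb$, provided that this point lies in $\Omega$. The label of a \textit{path} is the sequence of labels of its steps. We again write $a,b$ for the two concatenated words. A word has at most $C^n$ decompositions into $n$ elements of $W$, with a constant $C$. Define
$$\cL\Psi(g)=\rho^\sigma\sum\Psi(a^{-1}gb),$$
the sum being over all steps from $g$.

If a path leads from $g$ to $h$, then
\begin{equation}\label{inc}
|g(x_b)-x_a|\ll s_a+s_b,\qquad |h(\xi_b)-\xi_a|\ll s_a+s_b.
\end{equation}
Indeed, $w$ sends points far from $\xi_w$ to $x_w+O(s_w)$, and $w^{-1}$ sends points far from $x_w$ to $\xi_w+O(s_w)$. So it suffices to evaluate $gb=ah$ and $hb^{-1}=a^{-1}g$ at suitable points.

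It follows that for each $n$ there is a constant $A_n$ such that the paths of length $n$ which start in the ball $B(g,\rho^n)$, or end in $B(h,\rho^n)$, have respectively
\begin{equation}\label{count}
\ll\rho^{-\sigma n}N_{A_n\rho^n}(g)\quad\text{and}\quad\ll\rho^{-\sigma n}N^*_{A_n\rho^n}(h)
\end{equation}
labels. As Haar measure is invariant on both sides, for fixed $n$ and $\Psi\ge0$
\begin{equation}\label{dual}
\int_\Omega\cL^n\Psi\ll\int_\Omega\Psi N^*_{A_n\rho^n}.
\end{equation}

\begin{lem}\label{low}
There are $c_1,c_2\in(0,1)$ such that $\cL N_\delta\ge c_1N_{c_2\rho\delta}$ on $\Omega$ for all $\delta\le1$. Moreover, $\int_\Omega NN^*>0$.
\end{lem}

\begin{proof}
Let $x,y\in K$ and $|x-gy|\le2c_2\rho\delta$. Write $x=ax'$ and $y=by'$ with $x',y'\in K$, where $\rho\le s_a\le C_1\rho$ and $1/C_1\le g'(y)s_b/s_a\le1$. By (\ref{ren}), the pair $(a,b)$ labels a step from $g$ to some $h$, and $|x'-hy'|\le\delta$ if $c_2$ is small. The map $(a,b)$ multiplies the measure $m\times m$ by a factor $\asymp\rho^{2d}$. This gives the first claim.

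Integrate it over $\Omega$, use (\ref{dual}), and let $\rho,\delta\to0$. Since $\int_\Omega N_\delta\gg1$, we obtain the second claim.
\end{proof}

\section{Regular paths avoid small sets}

Fix an integer $k$ and a number $\Lambda$, to be chosen in Section 8. Put
$$f=N_{A_k\rho^k},\qquad\Phi=f+N_{A_1\rho}+N^*_{A_1\rho}.$$
A path is \textit{regular} if $\Phi<\Lambda$ at all its points. In this section constants may depend on $\Lambda$.

\begin{lem}\label{reg}
Let $B$ be a ball of radius $\rho^{2n}$, and let $I$ be an interval of length $\rho^i$, $0\le i\le n$. The regular paths of length $n$ which start in $B$ and have $x_a\in I$ have at most $C^n\rho^{-\sigma(n-i)}$ labels. The regular paths of length $n$ which end in $B$ have at most $C^n\rho^{-\sigma n}$ labels. Here $C$ does not depend on $n$.
\end{lem}

\begin{proof}
A step multiplies distances by $O(1/\rho)$. So two paths from $B$ whose first $j<n$ labels agree are within $\rho$ of each other after $j$ steps. The condition $x_a\in I$ leaves $O(1)^{i+1}$ choices for the first $i$ factors of $a$. By (\ref{inc}), each of these factors determines the corresponding factor of $b$ up to $O(1)$ choices. By (\ref{count}), each later label has $O(\Lambda\rho^{-\sigma})$ choices. For the second claim, argue backwards.
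\end{proof}

Given a starting point $g_0$, let $\nu_j$ be the measure which puts mass $\rho^{\sigma j}$ at the end of each regular path of length $j$ from $g_0$. Fix a constant $C_*$. We say that $Z>0$ \textit{controls} $j$ if
$$\nu_i(\Omega)\le C_*^{\,j-i+1}Z\qquad(0\le i\le j).$$
Let $\mathcal R_H\subset G$ be the set of maps given by integer matrices with determinant at most $H$. We shall impose the condition
\begin{equation}\label{dio}
\dist(g_0,\mathcal R_H)>\rho^2/H\qquad\text{for } H=\rho^{-1},\rho^{-2},\ldots,\rho^{-J}.
\end{equation}

\begin{lem}\label{avoid}
For each $\alpha<3$ there is $l_0$, and for each integer $l\ge l_0$ there is $J$, all independent of $k,\Lambda,C_*$, with the following property. Suppose that (\ref{dio}) holds, $j\ge J$, and $Z$ controls $j$. If $E$ is a union of at most $\rho^{-\alpha l}$ balls of radius $\rho^l$, then $\nu_j(E)=o(Z)$, uniformly in $g_0$, $j$ and $E$.
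\end{lem}

We first prove this for one positive $\alpha$, and then increase $\alpha$.

\subsection{The value $\alpha=\sigma/50$}

Put $n=\lfloor l/20\rfloor\ge1$, $\delta=\rho^n$, $r=\rho^l$, $H=\delta^{-7}$ and $\eta=\rho^2/H$, and take $J=l$. Write $\Delta(g)=\dist(g,\mathcal R_H)$. We claim that
\begin{equation}\label{marg}
\nu_j\{\Delta\le\rho^6\eta\}=o(Z)
\end{equation}
for every $j$ controlled by $Z$.

The set $\mathcal R_H$ is invariant under multiplication by words on either side, and its bounded points are $\gg1/H$ apart. Write $g=e^vR$, where $R\in\mathcal R_H$ and the vector field $v$ is regarded as a quadratic polynomial. Then $a^{-1}gb=e^{\tilde v}a^{-1}Rb$ with $\tilde v=\Ad(a^{-1})v$, and by (\ref{cf})
\begin{equation}\label{ad}
\|\Ad(a^{-1})v\|\asymp s_a^{-1}|v(x_a)|+|v'(x_a)|+s_a|v''|.
\end{equation}
So, as long as $\Delta<\eta$, the nearest point of $\mathcal R_H$ follows the labels of the path, and one step changes $\Delta$ by a factor $O(1/\rho)$ at most.

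Take a regular path $g_0,\ldots,g_j$ with $\Delta(g_j)\le\rho^6\eta$. Let $i$ be the largest integer such that $\Delta<\eta$ at $g_{j-i},\ldots,g_j$. By (\ref{dio}) we have $i<j$. Hence $\Delta(g_{j-i})\gg\rho\eta$ and $i\ge4$. Applying (\ref{ad}) to the last $i$ steps, we get $|v(x_a)|\ll s_a\|v\|$, where $v$ depends only on $g_{j-i}$. This confines $x_a$ to two intervals of length $O(s_a^{1/2})\le\rho^{\lfloor i/3\rfloor}$. By Lemma \ref{reg}, the left side of (\ref{marg}) is at most
$$\sum_{i\ge4}2C^i\rho^{\sigma\lfloor i/3\rfloor}C_*^{\,i+1}Z=o(Z).$$

Now let $\Delta(g)>\rho^6\eta$. We show that only $O(\log(1/\rho))$ paths of length $n$ from $g$ end in a given ball of radius $r$. Let $(a_i,b_i)$ be their words, regarded as matrices. Put $P_i=a_ia_0^{-1}$ and $P'_i=\pm b_ib_0^{-1}$. These integer matrices have norm $\ll1/\delta$, and with suitable signs
$$\|gP'_i-P_ig\|\ll r/\delta.$$

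Suppose that $P_1$ and $P_2$ do not commute. The linear map
$$X\mapsto(XP'_1-P_1X,\ XP'_2-P_2X)$$
has integer coefficients $\ll1/\delta$, so its nonzero singular values are $\gg\delta^3$. Hence $g$ is within $O(r\delta^{-4})$ of an invertible matrix $X_0$ in the kernel. For any $X$ in the kernel, $XX_0^{-1}$ commutes with $P_1$ and $P_2$, and is therefore scalar. So the kernel is spanned by one integer matrix, with entries $\ll\delta^{-3}$. This gives $\Delta(g)\ll r\delta^{-4}\le\delta^{16}$, which contradicts $\rho^6\eta\ge\delta^{15}$.

Thus the $P_i$ lie, up to sign, in a cyclic group. If it is finite or hyperbolic, there are $O(\log(1/\rho))$ of them. If it is parabolic and fixes a primitive vector $x$, then
$$a_i=\pm\bigl(a_0+k_i\,x\,(a_0^{\top}x^\perp)^{\top}\bigr),\qquad k_i\in\mathbb Z.$$
Since the letters of $a_0$ are bounded, $\|x\|\,\|a_0^\top x^\perp\|\gg q(a_0)$, and so $k_i=O(1)$. In every case each $a_i$ belongs to $O(1)$ paths, by (\ref{inc}).

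Apply (\ref{marg}) at the time $j-n$, together with Lemma \ref{reg}. We obtain
$$\nu_j(E)\ll o(Z)+Z\rho^{\sigma n-\alpha l}\log(1/\rho)=o(Z),$$
because $n\ge l/40$.

\subsection{Increasing $\alpha$}

Let $|A|_\delta$ denote the least number of balls of radius $\delta$ which cover $A$. We use Bourgain's projection theorem \cite{Bou} in the form given by He \cite[Theorem 1]{He}.

\medskip\noindent
\textbf{Projection theorem.} \textit{For $0<\beta<3$ and $\kappa'>0$ there is $\varepsilon>0$ such that the following holds for small $\delta$. Let $A$ lie in the unit ball of $\mathbb R^3$, with $|A|_\delta\ge\delta^{-\beta+\varepsilon}$ and $|A\cap B(x,\varrho)|_\delta\le\delta^{-\varepsilon}\varrho^{\kappa'}|A|_\delta$ for all $x$ and $\varrho\ge\delta$. Let a probability measure on lines through the origin give mass at most $\delta^{-\varepsilon}\varrho^{\kappa'}$ to the lines within angle $\varrho$ of any plane, for $\varrho\ge\delta$. Then for all lines outside a set of measure $\delta^\varepsilon$, the orthogonal projection $\pi$ satisfies $|\pi A'|_\delta\ge\delta^{-\beta/3-\varepsilon}$ for every $A'\subset A$ with $|A'|_\delta\ge\delta^\varepsilon|A|_\delta$.}
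\medskip

Let $\beta>0$ be the supremum of the $\alpha$ for which Lemma \ref{avoid} holds, and suppose that $\beta<3$. Take $\varepsilon$ for $\kappa'=\min(\beta,\sigma)/2$, and let $\varepsilon_1>0$ be much smaller. We shall prove the lemma for $\beta+\varepsilon_1$, which is a contradiction.

Let $l$ be large, so that $n=\lfloor l/3\rfloor\ge1/\varepsilon_1$. Put $\delta=\rho^n$ and $r=\rho^l$. We write $X\lesssim Y$ for $X\le\delta^{-O(\varepsilon_1)}Y$, with an absolute constant in the exponent. Suppose that, for arbitrarily small $\rho$, we have $\nu_j(E)\gg Z$, where $E$ consists of $\lesssim r^{-\beta}$ balls of radius $r$.

Put $\nu=\nu_{j-n}/Z$. Let $V(g)$ be the set of labels of regular paths of length $n$ from $g$ to $E$. By Lemma \ref{reg}, we have $\#V(g)\asymp\delta^{-\sigma}$ on a set of $\nu$-measure $\gg1$. Restrict $\nu$ to this set.

Apply Lemma \ref{avoid} with the exponent $\beta-\varepsilon_1$ at the scales $\rho^{l-n},\ldots,\rho^{l+n}$. It allows us to remove the heavy cubes at each of these scales, at the cost of mass $o(1)$. After that
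\begin{equation}\label{frost}
\nu(B(g,\varrho))\lesssim\varrho^\beta\qquad(r\delta\le\varrho\le r/\delta).
\end{equation}

Call the dyadic cubes with sides $r/\delta$, $r$ and $r\delta$ large, middle and small. By dyadic pigeonholing, starting from the small cubes, we keep mass $\gtrsim1$ and arrange the following. There are $M_0$ large cubes, each containing $\asymp M_1$ middle cubes, each of which contains $\asymp M_2$ small cubes, and all small cubes have comparable mass. By (\ref{frost}) the numbers
$$\Gamma_0=M_0(r/\delta)^\beta,\qquad\Gamma_1=M_0M_1r^\beta,\qquad\Gamma_2=M_0M_1M_2(r\delta)^\beta$$
are all $\gtrsim1$. Mark one point of the support in each small cube.

Fix a large cube, with coordinates $g=e^vg_*$. Let $V$ be the union of $V(g)$ over its marked points. Since $r/\delta\le\delta^2$, Lemma \ref{reg} gives $\#V\asymp\delta^{-\sigma}$. It also shows that the proportion of labels for which $u=x_a$ lies in an interval $I$ is
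\begin{equation}\label{dirs}
\ll(|I|/\rho)^\sigma\ \text{ if }|I|\ge\delta,\qquad\text{and}\quad o(1)\ \text{ if }|I|\ll\rho.
\end{equation}
Put $\pi^1_uv=v(u)$ and $\pi_u^2v=(v(u),v'(u))$. By (\ref{ad}), if one label sends two points into the same ball of $E$, then their values of $\pi^1_u$ differ by $O(r\delta)$, and their values of $\pi^2_u$ by $O(r)$.

We need an elementary bound. Let $A$ be a bounded set with $O(1)$ points in each ball of radius $\delta$, and fix $c>0$. For all labels except a proportion $o(1)$, every $A'\subset A$ with $\#A'\ge c\#A$ satisfies
\begin{equation}\label{weak}
|\pi^1_uA'|_\delta\gtrsim(\#A)^{1/3},\qquad|\pi^2_uA'|_\delta\gtrsim(\#A)^{2/3}.
\end{equation}
Indeed, suppose that one of these inequalities fails for a proportion $\gg1$ of labels. By H\"older's inequality and (\ref{dirs}), there are three such labels, with $u_1,u_2,u_3$ at least $\rho$ apart, whose sets $A'$ have $\gg\#A$ points in common. The values $v(u_i)$ determine $v$, and the kernels $(x-u_i)^2$ of the maps $\pi^2_{u_i}$ form a basis. In both cases the distortion is $\rho^{-O(1)}\lesssim1$. The trivial product bound in the first case, and the Loomis--Whitney inequality in the second, give a contradiction.

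Each marked point has a proportion $\gg1$ of the labels of $V$. Hence, for a proportion $\gg1$ of the labels, there are $\gg M_1$ middle cubes each containing $\gg M_2$ marked points with that label. This remains true if we discard a proportion $o(1)$ of the labels for each middle cube.

Apply the second bound in (\ref{weak}) to the set of middle cubes, and the first bound inside each of them, after rescaling. Middle cubes whose images under $\pi_u^2$ are far apart reach different balls. So each such label sends the marked points of the large cube into $\gtrsim M_1^{2/3}M_2^{1/3}$ balls of $E$.

For a fixed label, a ball is reached from $O(1)$ large cubes. By Lemma \ref{reg}, it is reached by $\ll\delta^{-\sigma}$ labels. Therefore
\begin{equation}\label{final}
r^{-\beta}\gtrsim M_0M_1^{2/3}M_2^{1/3}=r^{-\beta}(\Gamma_0\Gamma_1\Gamma_2)^{1/3}.
\end{equation}

It follows that every $\Gamma_i\lesssim1$. So $M_2=\delta^{-\beta+O(\varepsilon_1)}$, and each middle cube has mass $\gtrsim r^\beta$. By (\ref{frost}), the marked points of a rescaled middle cube satisfy the hypotheses of the projection theorem. The directions $(1,u,u^2)$ satisfy them by (\ref{dirs}), since a quadratic polynomial of norm $1$ is less than $\varrho$ in absolute value only on two intervals of length $O(\varrho^{1/2})$.

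Thus we may repeat the count with $\delta^{-\beta/3-\varepsilon}$ in place of $M_2^{1/3}$. Then (\ref{final}) becomes $1\gtrsim\delta^{-\varepsilon}$, which is false for small $\varepsilon_1$. Lemma \ref{avoid} is proved.

\section{Paths from a typical point are evenly spread}

Put $\theta=\rho^{3k}$, and let $\ell$ be an even integer, large in terms of $k$. Constants in this section do not depend on $\Lambda$.

\begin{lem}\label{slope}
Fix the first $\ell/2$ and the last $3k$ factors of $a\in W^\ell$, and choose the others uniformly at random. Then $\log s_a$ lies in any given interval of length $\theta$ with probability $\ll\theta$.
\end{lem}

\begin{proof}
Write $a=z_0u_1v_1z_1\ldots u_Mv_Mz_M$, where $M=\lceil4/\sigma\rceil$. Here each $u_i$ and $v_i$ consists of $3k$ random factors, and each $z_i$ of at least $3k$ factors. Fix the $z_i$. By (\ref{cf}), up to a constant and an error $O(\theta)$, the number $\log q(a)$ is a sum of $M$ independent terms
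$$\varphi_i(u_i)+\varphi'_i(v_i)+\log(1+r_{u_i}x_{v_i}),$$
with certain functions $\varphi_i,\varphi'_i$.

Let $1\le|\xi|\le1/\theta$, and let $S(x)$ be the mean of $c(u)(1+r_ux)^{\mathrm i\xi}$ over $u$, where $|c(u)|\le1$. Each of $r_u$ and $x_v$ lies in an interval $I$ of length at least $\theta$ with probability $\ll|I|^d$. Expanding the squares and integrating by parts, we get
$$\int_0^1\bigl(|S|^2+|S'/\xi|^2\bigr)dx\ll\mathbb E\min\Bigl(1,\frac1{|\xi(r_u-r_{u'})|}\Bigr)\ll|\xi|^{-d}.$$
On an interval of length $1/|\xi|$, the maximum of $|S|^2$ is at most $O(|\xi|)$ times the same integral over that interval. Hence $\mathbb E|S(x_v)|^2\ll|\xi|^{1-2d}$.

So the characteristic function of each term is $\ll|\xi|^{-\sigma/2}$, and that of the sum is $\ll|\xi|^{-2}$. Esseen's concentration inequality completes the proof.
\end{proof}

\begin{lem}\label{mix}
There are a constant $A$ and a set $E_*$, covered by $O(\rho^{-3\ell(3-\sigma/12)})$ balls of radius $\rho^{3\ell}$, such that for $g\in\Omega\setminus E_*$ and $h\in\Omega$
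$$\cL^\ell1_{B(h,\theta)}(g)\ll\theta^3N^*_{A\theta}(h)\,N_{A\rho^{\ell/2}}(g)+\theta^5.$$
\end{lem}

\begin{proof}
We may take $h$ from a fixed net of $O(\theta^{-3})$ points and double the radius. The constant $A$ may increase from line to line.

Divide $W^\ell$ into $O(\theta^{-3})$ classes $\omega$, according to the intervals of length $\theta$ which contain $x_a$, $r_a$ and $\log s_a$. Let $m_\omega$ put mass $\rho^{d\ell}$ at $x_a$ for each $a\in\omega$. Then $m_\omega(I)\ll|I|^d$ for $|I|\ge\rho^\ell$. If $|I|=\rho^{\ell/2}$, the conditions $x_a\in I$ and $a\in\omega$ leave $O(1)$ choices for the first $\ell/2$ and the last $3k$ factors. So Lemma \ref{slope} gives
\begin{equation}\label{class}
m_\omega(I)\ll\theta^{1+d}|I|^d\qquad(|I|=\rho^{\ell/2}).
\end{equation}

Let $a\in\omega$, $b\in\omega'$ and $a^{-1}gb\in B(h,2\theta)$. By (\ref{inc}) we have $|h(\xi_b)-\xi_a|\ll\theta$. So there are $\ll\theta^{-\sigma}N^*_{A\theta}(h)$ possible pairs of intervals for $r_a$ and $r_b$. By (\ref{ren}), this pair determines $z$ and $\lambda$ up to $O(\theta)$. Therefore, once $g$ and $\omega'$ are also given, there are $O(1)$ choices for $\omega$. Moreover
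$$g(x_b)-x_a=\tau+O(\theta\rho^\ell),$$
where $\tau\ll\rho^\ell$ depends only on $h,\omega,\omega'$.

Let $m_\omega^\tau$ be the translate of $m_\omega$ by $\tau$. The pair $\omega,\omega'$ contributes to the left side of the lemma at most a constant times
$$\theta\,N_{A\theta\rho^\ell}(g;m^\tau_\omega,m_{\omega'}).$$
Let $E_*$ be the set of $g$ at which one of these $O(\theta^{-9})$ functions $N_{A\theta\rho^\ell}$ differs by more than $\theta^{10}$ from the corresponding $N_{\rho^{\ell/2}}$. On the $\rho^{3\ell}$-neighbourhood of $E_*$ the difference still exceeds $\theta^{10}/2$. By Lemma \ref{sob}, this neighbourhood has measure $\ll\theta^{-29}\rho^{\sigma\ell/2}\le\rho^{\sigma\ell/4}$. This gives the required covering.

Outside $E_*$, replacing the scale $A\theta\rho^\ell$ by $\rho^{\ell/2}$ costs $O(\theta^5)$ in total. Now apply (\ref{class}) to both measures. Sum over the intervals for $x_b$, over the $O(1/\theta)$ intervals for $\log s_b$, and over the pairs of intervals for $r_a,r_b$. The result is
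$$\ll\theta\cdot\theta^{2+2d}\cdot N_{A\rho^{\ell/2}}(g)\cdot\theta^{-1}\cdot\theta^{-\sigma}N^*_{A\theta}(h),$$
as required.
\end{proof}

Put $\Psi=f\cdot1_{\{\Phi\ge\Lambda\}}$. The functions $\Phi$ converge in $L^2$ on a neighbourhood of $\Omega$. So on this neighbourhood
$$\varepsilon(\Lambda)=\limsup_{\rho\to0}\|(\Phi+1)1_{\{\Phi\ge\Lambda-1\}}\|_2\to0\qquad(\Lambda\to\infty).$$
We have $\Psi\ll\rho^{-k}$, and $\Phi$ varies by less than $1$ on a ball of radius $\theta$. Also, the value of $N^*_{A\theta}$ at the centre of such a ball is $\ll N^*_{A'\theta}$ throughout the ball, for a larger constant $A'$. Summing Lemma \ref{mix} over a net and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{loss}
\cL^\ell\Psi(g)\ll(\varepsilon(\Lambda)+o(1))\,N_{A\rho^{\ell/2}}(g)+o(1)\qquad(g\in\Omega\setminus E_*).
\end{equation}

\section{Proof of Theorem \ref{T3}}

The parameters are chosen in the following order. Take $l_0$ from Lemma \ref{avoid} for $\alpha=3-\sigma/20$. Put $k=\max(l_0,3)$, and choose $\ell$ as in Section 7. Let $J$ serve for all $l$ between $3k$ and $3\ell$. Then take $\Lambda$ large, and finally $\rho$ small. By avoiding countably many values of $\Lambda$, we may assume that the set $\{\Phi=\Lambda\}$ has measure zero for every $\rho$.

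Put $f'=N_{c_2A_k\rho^{k+1}}$, so that $\cL f\ge c_1f'$ by Lemma \ref{low}. Let $Z_j=\int f\,d\nu_j$. Then
\begin{equation}\label{rec}
Z_{j+1}=\int(\cL f-\cL\Psi)\,d\nu_j,
\end{equation}
and the integrand is nonnegative. We show that for an open set of starting points
\begin{equation}\label{surv}
Z_0>c_3,\qquad Z_{j+1}>\tfrac12c_1Z_j\quad(j\ge0),
\end{equation}
where $c_3>0$ is a constant.

\subsection{The case $j<J+\ell$}

By Lemma \ref{low}, for some $c_3>0$ the set $U_0=\{g\in\Omega:N>2c_3,\ N^*>0\}$ has positive measure. Almost every $g\in U_0$ satisfies $K^*\cap gK^*\ne\emptyset$, since near any other point $N^*_\delta$ vanishes for small $\delta$.

By (\ref{rec}),
$$Z_{j+1}\ge c_1Z_j-\cL^j|f-f'|(g_0)-\cL^{j+1}\Psi(g_0).$$
By (\ref{dual}) and Lemma \ref{sob}, the integrals of the last two terms over $g_0$ are $\ll\varepsilon(\Lambda)+o(1)$.

The set where $\Phi\ge\Lambda$ has measure $O(\Lambda^{-2})$, and $f>c_3$ on $U_0$ outside a set of measure $o(1)$. A bounded part of $\mathcal R_H$ has $O(H^2)$ points, so (\ref{dio}) also fails only on a set of measure $o(1)$. Hence, for large $\Lambda$, the points $g_0\in U_0$ which satisfy (\ref{dio}), and (\ref{surv}) for $j<J+\ell$, form a set of positive measure.

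For almost all of them, no point $a^{-1}g_0b$ with $a,b\in W^j$, $j\le J+\ell$, lies on $\partial\Omega$ or on $\{\Phi=\Lambda\}$. Choose such a $g_0$ with $K^*\cap g_0K^*\ne\emptyset$. The same inequalities then hold for all starting points in a neighbourhood $U$ of $g_0$.

\subsection{The case $j\ge J+\ell$}

Take any starting point in $U$, and suppose that (\ref{surv}) holds for all smaller indices. By (\ref{count}) we have $\nu_i(\Omega)\ll Z_{i-k}$ for $i\ge k$, and by Lemma \ref{reg} we have $\nu_i(\Omega)\ll_\Lambda Z_0$ for $i<k$. So $Z_j$ controls $j$, with a constant independent of $j$ and $\rho$.

Let $k\le n\le\ell$, $\delta\asymp\rho^n$ and $\delta'\asymp\rho^{n+1}$. By Lemma \ref{sob} and the Lipschitz bound, the set
$$\{|N_\delta-N_{\delta'}|>\rho^{\sigma n/4}\}$$
is covered by $O(\rho^{-3n(3-\sigma/6)})$ balls of radius $\rho^{3n}$. So Lemma \ref{avoid} applies to it, and also to $E_*$.

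Put $i=j+1-\ell$. We join the scales $A_k\rho^k$ and $A\rho^{\ell/2}$ by a chain of such pairs $\delta,\delta'$, and use Lemma \ref{avoid} at the times $i$ and $j$, together with Lemma \ref{reg}. After discarding paths of total $\nu_j$-mass $o(Z_j)$, we may assume that
$$g_i\notin E_*,\qquad N_{A\rho^{\ell/2}}(g_i)\le f(g_i)+o(1),\qquad f'(g_j)\ge f(g_j)-o(1).$$

Let $\tilde\nu$ be the remaining part of $\nu_j$. As $f<\Lambda$ on regular paths,
$$\int\cL f\,d\tilde\nu\ge c_1(1-o(1))Z_j.$$
On the other hand, (\ref{loss}) and the induction hypothesis give
$$\int\cL\Psi\,d\tilde\nu\le C\varepsilon(\Lambda)Z_i+o(Z_j)\le\bigl(C(2/c_1)^\ell\varepsilon(\Lambda)+o(1)\bigr)Z_j,$$
where $C$ does not depend on $\Lambda$. For large $\Lambda$ and small $\rho$, formula (\ref{rec}) now yields $Z_{j+1}>\frac12c_1Z_j$.

Thus every $g\in U$ is the starting point of arbitrarily long paths. By (\ref{inc}) the distance between $K$ and $gK$ is zero, so these sets intersect. This proves Theorem \ref{T3}, and with it Theorems \ref{T1} and \ref{T2}. \hfill$\square$

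\end{document}
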